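\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cleveref}

\title{Robust minimality of strong unstable foliations with higher-dimensional center}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Anosov diffeomorphisms, strong unstable foliations, minimality}
\subjclass{37D30, 37D20, 37C20}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\ep}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\om}{\omega}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{question}[equation]{Question}
\theoremstyle{remark}
\newtheorem*{notation}{\textbf{Notation}}

\begin{document}

\begin{abstract}
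We show that near a hyperbolic toral automorphism whose weak unstable
eigenvalues are real and simple, an open and dense set of smooth
diffeomorphisms has a minimal strong unstable foliation.
The center may have any dimension.
We also determine which intermediate foliations are minimal on such a set.
\end{abstract}

\maketitle

\section{Introduction}

The unstable foliation of an Anosov diffeomorphism of a torus is minimal,
meaning that all of its leaves are dense.
This holds because the conjugacy to the linear model straightens the leaves.
If the unstable bundle has a dominated splitting, then there is also a strong
unstable foliation. The conjugacy does not straighten this foliation, and its
minimality is a much harder question, even for small perturbations of a linear
map. Gogolev asked whether the strong and intermediate foliations of such
perturbations are robustly minimal \cite[Section 4]{Gog}, and on the 3-torus
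minimality was conjectured from numerical evidence in \cite{GMK}.

The case where the center, that is, the weak part of the unstable bundle, has
dimension one has recently seen much progress.
Avila, Crovisier, and Wilkinson proved that minimality is then a robust
property, provided that the stable and strong unstable bundles are not jointly
integrable \cite{ACW}. They set the goal of showing that it is open and dense,
and announced with Eskin, Potrie, and Zhang that it always holds on the
3-torus. Their argument makes one leaf cross a surface of codimension one built
from another leaf, and so it needs the center to be a line.
To our knowledge, no robustly minimal example was known with an expanding center
of higher dimension.

This paper shows that robust minimality is dense near any hyperbolic toral
automorphism whose center is a sum of eigenlines with distinct rates, however
many lines there are. In place of crossing, we use a counting argument along a
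single leaf. The same argument applies to the intermediate foliations.

\section{Statement of results}

Let $A$ be a hyperbolic automorphism of $\T^d$ with an invariant splitting
\[
    \R^d = L^s \oplus L_1 \oplus \cdots \oplus L_k, \qquad k \ge 2.
\]
Here $L^s$ is the stable subspace, $L_1, \ldots, L_{k-1}$ are lines, and $L_k$
has any positive dimension. Every eigenvalue on $L_i$ is assumed to be smaller
in modulus than every eigenvalue on $L_{i+1}$.
A diffeomorphism $f$ which is $C^1$ close to $A$ has a corresponding dominated
splitting $E^s \oplus E_1 \oplus \cdots \oplus E_k$, and for $i \le j$ it has
an invariant foliation $W^{i,j}$ tangent to $E_i \oplus \cdots \oplus E_j$.
The \emph{strong unstable foliation} is $W^{k,k}$ and the \emph{center} is
$E_1 \oplus \cdots \oplus E_{k-1}$.
Throughout, diffeomorphisms are $C^\infty$, and the words ``open'' and
``dense'' refer to the $C^\infty$ topology.

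\begin{thm} \label{thm:strong}
    There is a $C^1$ neighbourhood $\U$ of $A$ such that the strong unstable
    foliation is minimal for an open and dense set of $f \in \U$.
\end{thm}

The automorphism need not be irreducible.
The smallest case with a two-dimensional center is on $\T^4$; an example is the
companion matrix of $x(x-2)(x-4)(x-6)+1$.
\Cref{thm:strong} is the case $i=j=k$ of the following.

\begin{thm} \label{thm:all}
    For an open and dense set of $f \in \U$ and all $i \le j$, the foliation
    $W^{i,j}$ is minimal if and only if $L_1 \oplus \cdots \oplus L_j$ projects
    to a dense subset of $\T^d$.
\end{thm}

If $A$ is irreducible, then every non-zero invariant subspace projects densely.
Applying the theorem to both $f$ and $f^{-1}$ gives the next result.

\begin{cor} \label{cor:A}
    Suppose $A$ is irreducible and its eigenvalues are real with distinct
    moduli. For an open and dense set of $f$ in a $C^1$ neighbourhood of $A$,
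    each of the $d$ invariant one-dimensional foliations is minimal.
\end{cor}

In particular, Property $\mathcal{A}'$ of \cite{Gog} is open and dense, which
answers the question of robust minimality raised there on an open and dense set.

\medskip

The proof adds one direction at a time. Fix $1 \le l < j \le k$.
In \cref{sec:variations} we define what it means for $f$ to be
\emph{non-degenerate} for the pair $(l,j)$. Roughly, it means that whenever two
nearby strong unstable leaves move apart, they do so at a comparable rate in
the direction of $E_l$.

\begin{thm} \label{thm:criterion}
    If $f \in \U$ is non-degenerate for $(l,j)$, then every non-empty closed set
    saturated by $W^{l+1,j}$ contains a leaf of $W^{l,j}$.
\end{thm}

The closed set is not assumed to be invariant under $f$. This is the main
difficulty, since its iterates could accumulate on the whole torus while the set
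itself remains small. \Cref{sec:gaps} gives the proof.

\begin{thm} \label{thm:dense}
    Non-degeneracy for $(l,j)$ is an open condition.
    It is dense in any open subset of $\U$ on which $W^{l,j}$ is minimal.
\end{thm}

Openness is shown in \cref{sec:variations} and density in
\cref{sec:fixed,sec:kicks}.

\medskip

These results do not cover every perturbation, and the sets they produce are
only shown to be open in the $C^\infty$ topology. We also do not treat complex
eigenvalues in the center. The following remains open.

\begin{question}
    If $A$ is irreducible, is the strong unstable foliation minimal for every
    $f \in \U$?
\end{question}

\medskip

In related work, robust minimality is established for other partially
hyperbolic systems in \cite{BDU,PS,NRH}, by methods which need some
contraction in the center, and for a one-dimensional center in \cite{CP}.
The idea of letting two nearby leaves drift apart along the center comes from
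homogeneous dynamics \cite{Rat,BQ}. It is used for $u$-Gibbs measures in
\cite{Katz,ALOS,EPZ,BEFRH} and, in topological form, in \cite{ACW}.
Our non-degeneracy condition plays the role of the quantitative
non-integrability in those papers. \Cref{lemma:cone} adapts a cone argument from
\cite{BC} and \cite[Section 4]{Ham}, and \cref{lemma:porous} is an estimate of
mean porosity type, as in \cite{KR}. The use of random perturbations to obtain
density was proposed in \cite{ACW}.

\section{Coordinates} \label{sec:coords}

From now on, fix $1 \le l < j \le k$ and write
\begin{gather*}
    L^- = L^s \oplus L_1 \oplus \cdots \oplus L_{l-1}, \qquad
    L^\perp = L^- \oplus L_l, \\
    L^+ = L_{l+1} \oplus \cdots \oplus L_k, \qquad
    L' = L_{l+1} \oplus \cdots \oplus L_j.
\end{gather*}
Define $E^-$ and $E^+$ in the same way, and put
\[
    V = W^{l+1,k}, \quad U = W^{l,k}, \quad W^c = W^{l,l}, \quad
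    \F = W^{l+1,j}, \quad \G = W^{l,j}.
\]
Let $\pi$ be the projection to $L^+$ along $L^\perp$.
Choose an adapted Euclidean norm, a unit vector $e \in L_l$, and constants
$1 < \lam < \lam' < \mu$ such that
\[
    \|A|_{L^-}\| < \lam < |Ae| < \lam'
    \quad\text{and}\quad
    \|A^{-1}|_{L^+}\| < \mu^{-1}.
\]
We use the same letters for objects on $\T^d$ and their lifts to $\R^d$.
The neighbourhood $\U$ will be shrunk finitely many times, in a way that depends
only on $A$. Constants written $C$ or $c$ may depend on $f$ and may change from
line to line.

Call a graph over $L^+$ \emph{flat} if its slope is below a small fixed bound.
We use the following standard facts; see \cite{HPS} and \cite{Gog,GKS}.

\begin{enumerate}
\item The map $f$ takes flat graphs to flat graphs and expands distances in
them by a factor of at least $\mu$. It multiplies the distance between two flat
graphs, measured along $L^\perp$, by at most $\lam'$.

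\item Each leaf of $W^{i,i'}$ is a graph of small slope over
$L_i \oplus \cdots \oplus L_{i'}$. The leaves of $V$ are $C^\infty$, and their
jets of each order depend continuously on the point and on $f$.
A point $y$ lies in $U(x)$ if and only if $|f^{-n}y - f^{-n}x| = O(\lam^{-n})$.

\item The invariant bundles are H\"older continuous in the point. On
$C^2$ bounded sets, $E^+$ is also H\"older continuous in $f$ for the $C^1$
distance. Let $\alpha \in (0,1]$ be a common exponent.

\item There is a conjugacy $h$, with $hf = Ah$ and $h - \mathrm{id}$ bounded,
which depends continuously on $f$. A leaf of $W^{i,i'}$ is the intersection of a
leaf of $W^{i,k}$ with the preimage under $h$ of a translate of
$L^s \oplus L_1 \oplus \cdots \oplus L_{i'}$.
In particular, $h$ takes $W^{1,j}$ to a linear foliation.
\end{enumerate}

If two points of a flat graph have images under $\pi h$ at distance $\eta$, then
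by (1) their distance is at most $C\mu^{-n}(\|A^n\|\eta + 1)$ for every $n$.
Hence $\pi h$ maps any flat graph homeomorphically onto $L^+$, with uniformly
continuous inverse. For $u \in L'$, let $\Phi_u x$ be the point of $V(x)$ with
\[
    \pi h(\Phi_u x) = \pi h(x) + u.
\]
This is a continuous action of $L'$ whose orbits are the leaves of $\F$, and
$f \Phi_u = \Phi_{Au} f$. Let $Q$ be the unit ball of $L'$ and $Q_n = A^n Q$.
The leaf $W^c(x)$ consists of the points of $U(x)$ on which $\pi h$ equals
$\pi h(x)$, and it meets each leaf of $V$ inside $U(x)$ exactly once.

\medskip

For a point $x$ and a flat graph $\gamma$, let $\xi(x,\gamma) \in L^\perp$ be the
vector such that $x + \xi(x,\gamma) \in \gamma$.
Identify $L^\perp$ with $\R^d/E^+(x)$, and let $M_x : L^\perp \to L^\perp$ be the
map induced by $Df(x)$. Let $\om_x$ be the linear form which vanishes on
$E^-(x) \oplus E^+(x)$ and has $\om_x(e)=1$. Then
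\[
    \om_{fx} M_x = J(x)\, \om_x
\]
for a H\"older function $J$ with $\lam < |J| < \lam'$. By domination, there are
norms on $L^\perp$, continuous in $x$, in which $\|M_x\| \le |J(x)|$.
If $\gamma$ is a leaf of $V$ and $\xi = \xi(x,\gamma)$ is bounded, then
\begin{equation} \label{eq:step}
    \xi(fx, f\gamma) = M_x \xi + O(|\xi|^{1+\alpha}).
\end{equation}
Indeed, one reaches $fx + \xi(fx,f\gamma)$ from $f(x+\xi)$ by moving a distance
$O(|\xi|)$ along $f\gamma$, whose tangent planes there are within
$O(|\xi|^\alpha)$ of $E^+(fx)$.

\begin{notation}
Write $x_n = f^{-n}x$ and $J_n(x) = J(x_1) \cdots J(x_n)$.
When $x$ and a leaf $\gamma$ of $V$ are given, write
$\xi_n = \xi(x_n, f^{-n}\gamma)$ and $\om\xi_n = \om_{x_n}(\xi_n)$.
\end{notation}

\begin{lemma} \label{lemma:linear}
    If $a = |J_b(x)|\,|\xi_b|$ is small enough, then for $0 \le n \le b$,
    \[
        |J_n(x)|\,|\xi_n| \le Ca
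        \quad\text{and}\quad
        |J_n(x)\,\om\xi_n - J_b(x)\,\om\xi_b| \le C a^{1+\alpha}.
    \]
\end{lemma}
\begin{proof}
    In the norms above, \eqref{eq:step} shows that $|J_n||\xi_n|$ grows by a
    factor of at most $1 + C|\xi_n|^\alpha$ when $n$ is replaced by $n-1$.
    By downward induction, $|\xi_n| \le Ca\lam^{-n}$ and the product of these
    factors is at most two. At the same step, $J_n\,\om\xi_n$ changes by at most
    $Ca^{1+\alpha}\lam^{-n\alpha}$.
\end{proof}

\begin{lemma} \label{lemma:slide}
    Let $\gamma = V(y)$. If $|y-x| \le a$ and $|J_n(x)|\,|\xi_n| \le a$ for
    $0 \le n \le b$, then $|y_n - x_n| \le Ca/|J_n(x)|$ for these $n$.
    If this holds for all $n \ge 0$, then $y \in U(x)$.
\end{lemma}
\begin{proof}
    Let $D_n$ be the distance from $y_n$ to $x_n + \xi_n$. These points lie on
    the same leaf of $V$, and so $D_n \le \mu^{-1}(D_{n-1} + C|\xi_n|)$.
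    Now use $|J| < \lam' < \mu$.
\end{proof}

For $y \in U(x)$, define $H(x,y) = \lim_n J_n(y)/J_n(x)$. This is a positive
continuous cocycle. The next lemma is the usual non-stationary linearization,
applied to the space of $V$-leaves in a leaf of $U$; compare \cite{ALOS,ACW}.

\begin{lemma} \label{lemma:chi}
    For $z \in U(x)$ and $\gamma = V(z)$, the limit
    $\chi_x(z) = \lim_n J_n(x)\,\om\xi_n$ exists and is continuous in $(x,z)$.
    The maps $\chi_x : W^c(x) \to \R$ are uniformly proper homeomorphisms, and
    for $y,z \in U(x)$,
    \begin{equation} \label{eq:affine}
        \chi_y(z) = H(x,y) \big( \chi_x(z) - \chi_x(y) \big).
    \end{equation}
\end{lemma}
\begin{proof}
    As $U$ has small slope, $\xi_n$ lies in a narrow cone about $L_l$.
    Hence $|\om\xi_n|$ is comparable to $|\xi_n|$, which decays exponentially.
    By \eqref{eq:step}, consecutive terms of the sequence have ratio
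    $1 + O(|\xi_n|^\alpha)$. The limit is therefore locally uniform, and it is
    comparable to $|\xi_0|$ when $\xi_0$ is small. Properness follows from
    $\chi_{fx}(fz) = J(x)\chi_x(z)$.

    By \cref{lemma:slide}, the points $x_n$, $y_n$, $z_n$ are within
    $O(1/|J_n(x)|)$ of each other. The slopes of their leaves differ by $o(1)$,
    and so
    \[
        \xi(y_n,V(z_n)) = \xi(x_n,V(z_n)) - \xi(x_n,V(y_n)) + o(1/|J_n(x)|).
    \]
    This gives \eqref{eq:affine}. Since $\chi_y(z) = 0$ only when $z \in V(y)$,
    it also shows that $\chi_x$ is injective on the line $W^c(x)$.
\end{proof}

\section{Jets of leaves} \label{sec:jets}

The foliation $V$ is only H\"older continuous in general. This section shows that
a leaf nevertheless depends in a Lipschitz way on finitely many of its
derivatives at one point.

A flat graph through $x$ has an $r$-jet $(x,P_1,\ldots,P_r)$, where $P_i$ is a
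symmetric $i$-linear map from $L^+$ to $L^\perp$. We call $x$ the part of degree
zero. On jets, $A$ acts by a linear map $\hat A$ which preserves degrees.
The moduli of its eigenvalues, taken over all degrees, accumulate only at zero.
Fix $0 < \theta < \|A^{-1}\|^{-1}$ different from all of these moduli, and then
fix $r \ge 2$ such that
\begin{equation} \label{eq:r}
    \lam' \mu^{-r} < \theta.
\end{equation}
Suppose leaves $\gamma$ and $\gamma'$ of $V$ are the graphs of
$\Gamma,\Gamma' : L^+ \to L^\perp$. For $a \in L^+$, let $d_a(\gamma,\gamma')$ be
the Euclidean norm of the $(r-1)$-jet of $\Gamma' - \Gamma$ at $a$.

\begin{lemma} \label{lemma:cone}
    For $f \in \U$, any two leaves of $V$ satisfy
    \[
        |D^r(\Gamma'-\Gamma)(a)| \le C\, d_a(\gamma,\gamma').
    \]
    Moreover, if $x \in \gamma$ and $d_{\pi x}(\gamma,\gamma')$ is small enough
    in terms of $n$, then
    \[
        d_{\pi x_n}(f^{-n}\gamma, f^{-n}\gamma')
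        \le C\theta^{-n} d_{\pi x}(\gamma,\gamma').
    \]
    These estimates are locally uniform in $f$.
\end{lemma}
\begin{proof}
    Let $F$ be the smooth map induced by $f$ on $r$-jets, and let $\Sigma$ be the
    set of jets of leaves of $V$. Then $\Sigma$ is $F$-invariant and is the graph
    of a periodic continuous function over the part of degree zero.

    The derivative $DF$ is block triangular with respect to degree. Its diagonal
    block is $Df$ in degree zero. In positive degree it is
    $P \mapsto M P \circ T^{-1}$, where $T$ and $M$ are the maps which $Df$
    induces on the tangent plane of the graph and on the quotient by this plane.
    These blocks involve only $Df$ and $P_1$, so after shrinking $\U$ they are as
    close as we like to the blocks of $\hat A$. The remaining blocks are bounded.
    They become small if the norm in degree $i$ is multiplied by $t^i$ for a
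    small $t > 0$ depending on $f$. We may thus assume that $DF$ is close to
    $\hat A$ near $\Sigma$.

    Write $v = v^> + v^<$ according to the eigenvalues of $\hat A$ of modulus
    greater or less than $\theta$, and use adapted norms in each degree.
    Degree zero belongs to the first part, and by \eqref{eq:r} degree $r$ belongs
    to the second. Consider two distinct points of $\Sigma$, and let $v_n$ be the
    difference of their images under $F^{-n}$. There is $\delta > 0$ such that
    whenever $|v_n| < \delta$,
    \begin{align*}
        |v_n^<| > |v_n^>| \quad&\Longrightarrow\quad
            |v_{n+1}^<| > |v_{n+1}^>| \ \text{ and }\
            |v_{n+1}^<| \ge \theta^{-1}|v_n^<|, \\
        |v_n^<| \le |v_n^>| \quad&\Longrightarrow\quad
            |v_{n+1}^>| \le \theta^{-1}|v_n^>|.
    \end{align*}
    We claim that the first case cannot occur if $v_0$ is small enough.
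    If it does, let $n$ be the first time that $|v_n| \ge \delta$.
    Then $|v_0| \le C\theta^n$, and $n \to \infty$ as $v_0 \to 0$.
    The part of $v_n$ of degree zero has size at most
    $C(\theta\,\|Df^{-1}\|)^n$, which tends to zero. This contradicts the uniform
    continuity of the function whose graph is $\Sigma$.

    Apply the claim to the jets of $\gamma$ and $\gamma'$ over $a$. As $v_0^>$
    involves only degrees less than $r$, this gives the first estimate when
    $d_a$ is small. Otherwise the estimate holds because $D^r\Gamma$ and
    $D^r\Gamma'$ are bounded. If $v_0$ is small in terms of $n$, then the second
    case occurs at all times up to $n$, so $|v_n| \le C\theta^{-n}|v_0|$.
    The leaves have bounded derivatives of order $r$, and the second estimate
    follows.
\end{proof}

\begin{cor} \label{cor:norms}
    For each $R > 1$, the three quantities
    \[
        d_a(\gamma,\gamma'), \qquad
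        \|\Gamma'-\Gamma\|_{C^r(B(a,R))}, \qquad
        \sup_{B(a',1/R)} |\Gamma'-\Gamma|
    \]
    are comparable whenever $|a-a'| \le R$. Further,
    $d_{a'}(f^{\pm1}\gamma, f^{\pm1}\gamma') \le C d_a(\gamma,\gamma')$ whenever
    $|a' - A^{\pm1}a| \le R$. The constants depend on $R$ and are locally uniform
    in $f$.
\end{cor}
\begin{proof}
    Gronwall's inequality and \cref{lemma:cone} give
    $d_{a'} \le e^{C|a-a'|} d_a$, and so the first two quantities are comparable.
    On a ball of small radius $t$ about $a'$, the Taylor polynomial of degree
    $r-1$ of $\Gamma'-\Gamma$ has supremum at least $ct^{r-1}d_{a'}$, while the
    remainder is at most $Ct^r d_{a'}$. This deals with the third quantity.
    The last statement follows because $f^{\pm1}$ is Lipschitz and is a bounded
    distance from $A^{\pm1}$.
\end{proof}

\section{Variations} \label{sec:variations}

Suppose $g_i \to f$, and let $\Gamma_i$ and $\Gamma_i'$ define leaves of $V$ for
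$g_i$, both converging to $V(x)$. Suppose that, for some scalars $c_i$, the
functions $c_i(\Gamma_i' - \Gamma_i)$ converge locally uniformly to a limit which
is not identically zero. We regard the limit as a function
$\zeta : V(x) \to L^\perp$ and call it a \emph{variation} along $V(x)$.
It is \emph{normalized at $x$} if its $(r-1)$-jet there has norm one.

\Cref{cor:norms} and \eqref{eq:step} give the following properties.
\begin{enumerate}
\item Any such sequence of pairs of distinct leaves yields a variation, after
normalizing and passing to a subsequence.
\item A variation is of class $C^{r-1,1}$ and does not vanish identically on any
ball.
\item If $f_i \to f$, $x_i \to x$, and $\zeta_i$ is a variation for $f_i$
normalized at $x_i$, then a subsequence converges to a variation for $f$
normalized at $x$.
\item The formula $(\mathcal{L}\zeta)(fy) = M_y\zeta(y)$ defines a bijection from
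the variations along $V(x)$ to those along $V(fx)$.
\end{enumerate}
Here, (3) uses a diagonal argument.

A variation along $V(x)$ is \emph{degenerate at $x$} if $\om_y(\zeta(y)) = 0$ for
all $y \in \F(x)$. The map $f$ is \emph{non-degenerate} if no variation is
degenerate at any point. As $\om$ and $\Phi$ depend continuously on $f$, item (3)
shows that this is an open condition.

\begin{lemma} \label{lemma:spread}
    If $f$ is non-degenerate, there are $c>0$ and $q \in \mathbb{N}$ with the
    following property. Whenever $D = d_{\pi x}(V(x),\gamma') < c$, there is
    $u_0 \in Q_q$ such that
    \[
        |\om_y(\xi(y,\gamma'))| \ge cD
        \qquad\text{for all } y = \Phi_u x \text{ with } u \in u_0 + Q_{-q}.
    \]
\end{lemma}
\begin{proof}
    Otherwise, take a counterexample for $c = 1/i$ and $q = i$, for every $i$.
    A subsequence yields a variation $\zeta$ along some $V(x)$.
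    The function $u \mapsto \om(\zeta(\Phi_u x))$ is non-zero somewhere, and so is
    bounded away from zero on a ball. The convergence is uniform on this ball,
    which gives a contradiction for large $i$.
\end{proof}

\section{Slices and gaps} \label{sec:gaps}

This section proves \cref{thm:criterion}. Assume that $f$ is non-degenerate and
that $Z \subset \T^d$ is non-empty, closed, and saturated by $\F$.
For $x \in Z$, define the \emph{slice}
\[
    S_x = \chi_x \big( Z \cap W^c(x) \big) \subset \R.
\]
By \cref{lemma:chi}, if $x^{(i)} \to x$, then every limit of points of
$S_{x^{(i)}}$ lies in $S_x$. Extend the action to $Z \times (0,\infty)$ by
\[
    \Phi_u(x,\sigma) = \big( \Phi_u x,\ H(x,\Phi_u x)\,\sigma \big).
\]
By \eqref{eq:affine}, the rescaled slice $S_x/\sigma$ is constant on each orbit.

Let $K \ge 1$ be a constant, depending only on $f$, to be fixed in
\cref{lemma:gap}. Say that a closed set $S \subset \R$ containing zero has
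\emph{reach} at least $N$ if there are $a \le 0 \le a'$ in $S$ such that
$a' - a \ge N$ and no component of $[a,a'] \setminus S$ is longer than $K$.
One may take $a'-a \le N+2K$, so this property passes to limits. Note that
\begin{equation} \label{eq:reach}
    \text{if } 1 \le |w| \le K, \text{ then } S \cup (S+w)
    \text{ has reach at least } N+1.
\end{equation}
For $\ep > 0$ and integers $N \ge 0$, define the compact sets
\[
    X_N = \{ (x,\sigma) \in Z \times [\ep,2\ep] :
             S_x/\sigma \text{ has reach at least } N \}.
\]

\begin{prop} \label{prop:reach}
    If $\ep$ is small enough, then every $X_N$ is non-empty.
\end{prop}

The idea is that two close returns of one orbit carry the same rescaled slice.
As they drift apart along $W^c$, they produce a set of larger reach.
If the reach cannot increase, the orbit must avoid $X_N$ while this happens.
This creates too many gaps in its set of return times.

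Suppose that the proposition fails for some small $\ep$.
Let $\nu$ be a $\Phi$-invariant probability measure on $Z$. The measure
$\hat\nu = \nu \times d\sigma/\sigma$ is invariant under the extended action.
As $\hat\nu(X_0) > 0$, there is $N$ and a compact set
$Y \subset X_N \setminus X_{N+1}$ with $\hat\nu(Y) > 0$.
Let $Y' \subset Y$ be a compact set of positive measure and of diameter less than
$\eta$, where $\eta$ is chosen in \cref{lemma:gap}.
Write $|\cdot|$ for Lebesgue measure on $L'$.

\begin{lemma} \label{lemma:many}
    There is $c > 0$ such that for every $n \ge 1$, some $(x,\sigma)$ has a set of
    return times
    \[
        T = \{ t \in Q_n : \Phi_t(x,\sigma) \in Y' \}
    \]
    with $|T| \ge c\,|Q_n|/n$.
\end{lemma}
\begin{proof}
    By invariance, the integral of $|T|$ with respect to $\hat\nu$ is
    $|Q_n|\,\hat\nu(Y')$. For $t \in Q_n$, the cocycle satisfies
    $|\log H(x,\Phi_t x)| \le Cn$. Hence $T$ is empty outside a set of
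    $\hat\nu$-measure at most $Cn$.
\end{proof}

Fix such an $n$ and $(x,\sigma)$. With $q$ as in \cref{lemma:spread}, say that
$t \in T$ has a \emph{gap at scale $b$} if
\[
    (t + u_0 + Q_{b-q}) \cap T = \varnothing
    \quad\text{for some } u_0 \in Q_{b+q}.
\]
For $t \in T$, let $y(t)$ be the lift of $\Phi_t x$ to a fixed ball in $\R^d$ of
radius $\eta$. Let $a_0$ be the image of the center of this ball under $\pi h$,
and put $a_b = A^{-b}a_0$. Then $\pi f^{-b}y(t)$ stays a bounded distance from
$a_b$. Define
\[
    \rho_b(t,t') = \ep^{-1}\, |J_b(y(t))|\;
        d_{a_b}\big( f^{-b}V(y(t)),\, f^{-b}V(y(t')) \big).
\]
By \cref{cor:norms}, $\rho_{b+1} \le C_1\rho_b$ for a constant $C_1$.
For fixed $b$, the function $\rho_b$ tends uniformly to zero with $\eta$.

\begin{lemma} \label{lemma:gap}
    There are $R$ and $K$, depending only on $f$, such that the following holds
    if $\ep$ is small and $\eta$ is small in terms of $\ep$ and $Y$.
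    If $\rho_m(t,t') \le R$ for all $0 \le m < b$ and $\rho_b(t,t') > R$, then $t$
    has a gap at scale $b$.
\end{lemma}
\begin{proof}
    Write $y = y(t)$, $z = y(t')$, and $\gamma = V(z)$.
    We have $R < \rho_b \le C_1R$. Apply \cref{lemma:spread} to $y_b$ and
    $f^{-b}\gamma$ to obtain $u_0$. We show that $t + A^b(u_0 + Q_{-q})$ misses
    $T$. Suppose instead that $t + A^b u \in T$ for some $u \in u_0 + Q_{-q}$.
    Put
    \[
        y' = \Phi_{A^b u}\,y \quad\text{and}\quad z' = \Phi_{A^b u}\,z,
    \]
    and let $\sigma_y, \sigma_z, \sigma_{y'}, \sigma_{z'}$ be the second
    coordinates of the corresponding points on the orbit of $(x,\sigma)$. Then
    \begin{equation} \label{eq:scales}
        \frac{\sigma_{y'}}{\sigma_y}
        = \frac{J_b(y')}{J_b(y)}\, H(y_b, \Phi_u y_b),
    \end{equation}
    and the same holds with $z$ in place of $y$. Both $\sigma_y$ and
    $\sigma_{y'}$ lie in $[\ep,2\ep]$ and $u$ is bounded, so $J_b(y')$ is
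    comparable to $J_b(y)$.

    Let $\xi_m = \xi(y'_m, f^{-m}\gamma)$. By \cref{lemma:spread} and
    \cref{cor:norms}, there are $c'$ and $C'$, depending only on $f$, such that
    \[
        |J_b(y')\,\om\xi_b| \ge c'R\ep
        \quad\text{and}\quad
        |J_b(y')|\,|\xi_b| \le C'R\ep.
    \]
    Set $R = 3/c'$. For a suitable $K$ and all small $\ep$,
    \cref{lemma:linear} gives
    \begin{equation} \label{eq:offset}
        2\ep \le |J_m(y')\,\om\xi_m| \le K\ep
        \quad\text{and}\quad
        |J_m(y')|\,|\xi_m| \le C\ep
        \qquad (0 \le m \le b).
    \end{equation}
    Also, $\pi h(z') - \pi h(y') = \pi h(z) - \pi h(y)$, and so $|z'-y'|$ is
    bounded. \Cref{lemma:slide} now applies to both pairs and gives
    \begin{equation} \label{eq:close}
        |z_m - y_m| + |z'_m - y'_m| \le C\lam^{-m} \qquad (0 \le m \le b).
    \end{equation}

    Suppose that this situation occurs for a sequence of values $\eta \to 0$,
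    with $\ep$ and $Y$ fixed. Then $b \to \infty$. After translating by $\Z^d$ and
    passing to a subsequence, $(y',\sigma_{y'})$ converges to some
    $(\bar y,\bar\sigma) \in Y$, the points $z'$ converge to some $\bar z \in Z$,
    and the sets $S_x/\sigma$ converge on compact intervals to a set $S$ of reach
    at least $N$. By \eqref{eq:close}, $\bar z \in U(\bar y)$. The two limit
    points have the same image under $\pi h$, so $\bar z \in W^c(\bar y)$.
    By \eqref{eq:offset}, the number $w = \chi_{\bar y}(\bar z)/\bar\sigma$
    satisfies $1 \le |w| \le K$.

    Next, \eqref{eq:scales} gives
    \[
        \frac{\sigma_{z'}}{\sigma_{y'}}
        = \frac{\sigma_z}{\sigma_y} \cdot \frac{J_b(y)}{J_b(z)} \cdot
          \frac{H(z_b,\Phi_u z_b)}{H(y_b,\Phi_u y_b)} \cdot
          \frac{J_b(z')}{J_b(y')}.
    \]
    By \eqref{eq:close}, H\"older continuity, and dominated convergence, the first
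    three factors tend to one and the last tends to $H(\bar y,\bar z)$.
    Since the rescaled slice is constant on the orbit,
    \[
        \bar\sigma S \subset S_{\bar y}
        \quad\text{and}\quad
        H(\bar y,\bar z)\,\bar\sigma S \subset S_{\bar z}.
    \]
    By \eqref{eq:affine}, $S_{\bar y}/\bar\sigma$ contains $S \cup (S+w)$.
    Then \eqref{eq:reach} shows that $(\bar y,\bar\sigma) \in X_{N+1}$, which is
    impossible for a point of $Y$.
\end{proof}

Choose $n_0$ so that for $u \in Q_{-n_0}$, the map $\Phi_u$ moves points by less
than a quarter of the length of the shortest non-zero vector in $\Z^d$.
Let $\mathcal{B}(t)$ be the set of scales $0 \le b \le n+n_0$ at which $t$ has a
gap.

\begin{lemma} \label{lemma:porous}
    There is $C$, independent of $n$, such that
    $\int_T (\#\mathcal{B}(t))^2\,dt \le C\,|Q_n|$.
\end{lemma}
\begin{proof}
    Take $m_0$ such that $Q + Q \subset Q_{m_0}$ and put $q' = q + m_0$.
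    Let $\Omega_b$ be the set of $u \in L'$ such that $u + Q_{b+q'}$ meets $T$ and
    $u + Q_{b-q'}$ does not. No point lies in more than $2q'$ of these sets.
    If $t$ has a gap at scale $b$, then $t + u_0 + Q_{b-q'}$ lies in $\Omega_b$
    and in $t + Q_{b+q'}$. Therefore
    \[
        \#\mathcal{B}(t) \le C\sum_b \varphi_b(t),
        \quad\text{where}\quad
        \varphi_b(t) = \frac{|\Omega_b \cap (t + Q_{b+q'})|}{|Q_b|}.
    \]
    By Fubini's theorem and the bounded overlap,
    \[
        \sum_{b' \le b} \int \varphi_b\,\varphi_{b'}
        \le \frac{C}{|Q_b|} \int_{\Omega_b} \sum_{b' \le b}
            \big| \Omega_{b'} \cap (u + Q_{b+q'+m_0}) \big|\,du
        \le C\,|\Omega_b|.
    \]
    All of the $\Omega_b$ with $b \le n+n_0$ lie in $Q_{n+n_0+q'+m_0}$.
    Summing over $b$ and using the bounded overlap again gives the result.
\end{proof}

\begin{proof}[Proof of \cref{prop:reach}]
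    By \cref{lemma:porous}, the set where $\#\mathcal{B}(t) > n^{2/3}$ has measure
    at most $Cn^{-4/3}|Q_n|$. For large $n$, this is less than $|T|/2$ by
    \cref{lemma:many}. There are only $e^{o(n)}$ sets of at most $n^{2/3}$ scales.
    Hence there is $T_0 \subset T$, with $|T_0| \ge e^{-o(n)}|Q_n|$, on which
    $\mathcal{B}(t)$ is a fixed set $\mathcal{B}$ with at most $n^{2/3}$ elements.

    We construct $T_0 \supset T_1 \supset \cdots \supset T_{n+n_0}$ such that
    $\rho_m \le R$ on $T_b \times T_b$ for all $m \le b$. This holds for $b=0$ as
    $\eta$ is small. Suppose that $T_{b-1}$ is given. If $b \notin \mathcal{B}$,
    then \cref{lemma:gap} shows that we may take $T_b = T_{b-1}$.
    If $b \in \mathcal{B}$, let $\bar J$ be the supremum of $|J_b(y(t))|$ over
    $T_{b-1}$. Since $\rho_b \le C_1R$, the $(r-1)$-jets over $a_b$ of the leaves
    $f^{-b}V(y(t))$, for $t \in T_{b-1}$, lie in a ball of radius
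    $2C_1R\ep/\bar J$. The space of jets has finite dimension, so this ball can be
    cut into a bounded number $C_2$ of pieces of diameter $R\ep/\bar J$.
    One piece defines a set $T_b$ with $|T_b| \ge |T_{b-1}|/C_2$.
    For $b = n+n_0$, this gives
    \[
        |T_b| \ge C_2^{-n^{2/3}}|T_0| \ge e^{-o(n)}|Q_n|,
    \]
    which tends to infinity with $n$.

    On the other hand, take $t,t' \in T_b$. By \cref{lemma:slide}, the points
    $f^{-b}y(t)$ and $f^{-b}y(t')$ are within $C\lam^{-b}$ of each other.
    Fix a lift of $x$ and write $y(t) = \Phi_t x + v(t)$ with $v(t) \in \Z^d$.
    Then
    \[
        f^{-b}y(t) = \Phi_{A^{-b}t}(x_b) + A^{-b}v(t),
    \]
    where $A^{-b}t \in Q_{-n_0}$. For large $n$, the choice of $n_0$ forces
    $v(t) = v(t')$. Thus $t - t' = \pi h(y(t)) - \pi h(y(t'))$, and so $T_b$ has
    bounded diameter. This is a contradiction.
\end{proof}

\begin{proof}[Proof of \cref{thm:criterion}]
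    For every small $\ep$, \cref{prop:reach} gives a slice which is $2K\ep$-dense
    in $[0,1/\ep]$ or in $[-1/\ep,0]$. Passing to a limit, some slice $S_x$
    contains a half-line starting at zero. As $Z$ is saturated by $\F$, it then
    contains one of the two components of $\G(x) \setminus \F(x)$. This component
    contains arbitrarily large balls of $\G(x)$, and a limit of such balls is a
    leaf of $\G$ inside $Z$.
\end{proof}

\section{The fixed leaf} \label{sec:fixed}

To prove \cref{thm:dense}, we first remove degenerate variations at the fixed
point $p = h^{-1}(0)$. The next section then brings every leaf close to $p$.

\begin{prop} \label{prop:fixed}
    For an open and dense set of $f \in \U$, no variation is degenerate at $p$.
\end{prop}

Openness follows from item (3) of \cref{sec:variations}. For density, fix $f$.
Let $P \subset V(p)$ be the graph over a small closed ball centered at $\pi p$, so
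that $f^{-1}P$ lies in the interior of $P$. The operator $\mathcal{L}$ acts on
functions from $P$ to $L^\perp$. Let $\mathcal{J}$ be the vector space of functions
$\zeta$ on $P$ for which there are $\zeta_n$ with
\[
    \mathcal{L}^n \zeta_n = \zeta
    \quad\text{and}\quad
    \sup_n \theta^n \|\zeta_n\|_{C^{r-1,1}(P)} < \infty.
\]
This space depends only on the restriction of $f$ to a neighbourhood of $f^{-1}P$.

\begin{lemma} \label{lemma:finite}
    The space $\mathcal{J}$ has finite dimension, and it contains the restriction
    to $P$ of every variation along $V(p)$.
\end{lemma}
\begin{proof}
    The second statement follows from the second estimate in \cref{lemma:cone},
    together with \cref{cor:norms}. For the first, suppose that
    $\zeta \in \mathcal{J}$ has zero $(r-1)$-jet at $p$. The maps $M_y$ are
    invertible and smooth along $P$, so the same is true of each $\zeta_n$. Then
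    \[
        |\zeta(y)| \le C(\lam')^n\,\theta^{-n}\,|y_n - p|^r
                   \le C(\lam'\mu^{-r}\theta^{-1})^n,
    \]
    and $\zeta = 0$ by \eqref{eq:r}.
\end{proof}

\begin{lemma} \label{lemma:nonrec}
    For any $N$, there are distinct points $y^1,\ldots,y^N \in \F(p)$ in the
    interior of $P$, and an open set $\Omega \subset \T^d$ containing them, such
    that the closure of $\Omega$ misses $f^{-1}P$ and $f^n y^i \notin \Omega$ for
    all $i$ and all $n \ge 1$.
\end{lemma}
\begin{proof}
    Choose distinct points $z^1,\ldots,z^N \in \F(p)$ in the interior of
    $P \setminus f^{-1}P$. The leaf $V(p)$ projects injectively to $\T^d$, so no
    forward iterate of one of these points equals any of them.
    Let $\Omega$ and $\Omega'$ be the unions of the balls of radius $\rho$ and
    $20\rho$ about the $z^i$. The first return time of $\Omega'$ to itself tends to
    infinity as $\rho \to 0$.

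    Start with the disc of radius $\rho/2$ about $z^i$ in $\F(p)$. At each step,
    take inside the image of the current disc a disc whose radius is $\mu$ times
    larger, up to a maximum of $5\rho$. If the new disc meets $\Omega$, then it lies
    in $\Omega'$. For small $\rho$, enough time has then passed since the start or
    the last replacement for its radius to have reached $5\rho$. Replace it by a
    subdisc of radius $\rho/2$ which misses $\Omega$. The preimages of these discs
    are nested, and we take $y^i$ in their intersection.
\end{proof}

\begin{proof}[Proof of \cref{prop:fixed}]
    Apply \cref{lemma:nonrec} with $N = \dim\mathcal{J}$. For $i = 1,\ldots,N$ in
    turn, choose a point $\tilde y^i \in P$ close to $y^i$ and a linear form
    $\beta_i$, close to $\om_{y^i}$, which vanishes on $E^+(\tilde y^i)$. Put
    \[
        \mathcal{J}_i = \{ \zeta \in \mathcal{J} :
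            \beta_m(\zeta(\tilde y^m)) = 0 \text{ for all } m \le i \}.
    \]
    Unless every element of $\mathcal{J}_{i-1}$ vanishes on a ball about $y^i$, the
    choice can be made so that $\mathcal{J}_i \ne \mathcal{J}_{i-1}$.
    In the end, every element of $\mathcal{J}_N$ vanishes on some ball.

    Let $\Psi$ be a diffeomorphism supported in $\Omega$ such that, for each $i$,
    \[
        \Psi(\tilde y^i) = y^i, \qquad
        D\Psi\, E^+(\tilde y^i) = E^+(y^i), \qquad
        \om_{y^i} \circ D\Psi(\tilde y^i) = \beta_i.
    \]
    If the choices above are close enough, then $\Psi$ can be taken as close to the
    identity as desired. Put $g = f \circ \Psi$. As $g = f$ near $f^{-1}P$, the
    point $p$, the disc $P$, and the space $\mathcal{J}$ are the same for $g$.

    From time one onwards, the $g$-orbit of $\tilde y^i$ is the $f$-orbit of $y^i$,
    and $g = f$ near each point of this orbit. The unstable part of the conjugacy
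    and the bundle $E^-$ are both determined by the forward orbit. Hence
    $\tilde y^i \in \F_g(p)$, and $E^-$ is unchanged at $fy^i$. The choice of
    $D\Psi$ ensures that $E^+$ is also unchanged there. It follows that the form
    $\om$ for $g$ at $\tilde y^i$ is a non-zero multiple of $\beta_i$.
    A variation for $g$ which is degenerate at $p$ would therefore restrict to an
    element of $\mathcal{J}_N$. This is impossible, as a variation does not vanish
    on a ball.
\end{proof}

\section{Random kicks} \label{sec:kicks}

\begin{prop} \label{prop:visit}
    Suppose $\G$ is minimal for $f$, and let $O \subset \T^d$ be non-empty and open.
    Then $f$ is a limit of maps $g$ for which every leaf of $\F_g$ has a forward
    iterate meeting $O$.
\end{prop}

Fix $m \ge 2$. It is enough to find $g$ arbitrarily $C^m$ close to $f$.
For small $\rho$, take a maximal $\rho$-separated subset of $\T^d$. About each of
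its points, place a copy $\psi_i$ of a fixed bump function, rescaled so that it
equals one on the ball of radius $\rho$ and is supported in the ball of radius
$2\rho$. Let the $\tau_i$ be independent and uniform in $[-1,1]$, and put
\[
    \psi = \sum_i \tau_i\psi_i, \qquad \delta = \rho^{m+1}, \qquad
    g = f + \delta\psi\,e.
\]
Then $|\psi| \le C$ and $\|g-f\|_{C^m} \le C\rho$. Objects without a subscript $g$
refer to $f$.

Write $J^i(y) = J(y) \cdots J(f^{i-1}y)$, and let $\ep > 0$ be a small constant.
Let $n(y)$ be the last time $n$ at which $\delta\,|J^n(y)| \le \ep$, and define
\[
    \sigma(y) = \delta J^{n(y)}(y)
    \quad\text{and}\quad
    s(y) = \sum_{i \ge 0} \frac{\psi(f^i y)}{J^{i+1}(y)}.
\]
Note that $n(y) = O(\log 1/\rho)$ and $|\sigma(y)| \ge \ep/\lam'$.
Choose $\kappa \ge 2m+2$ so that $\|A^{n(y)}\|\rho^\kappa$ tends uniformly to zero
with $\rho$. Say that $y^* \in \R^d$ is \emph{attached} to $y$ if
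\[
    |\xi(y,V_g(y^*))| \le \rho^\kappa
    \quad\text{and}\quad
    |\pi h_g(y^*) - \pi h(y)| \le \rho^\kappa.
\]

Let $G$ be the set of $(x,t) \in \T^d \times \R$ such that the $\F$-leaf through
the point of $W^c(x)$ with $\chi_x = t$ has a forward iterate meeting $O$.
This set is open. It is dense in each $\{x\} \times \R$, because the forward
iterates of the $\F$-saturation of an arc of $W^c$ contain arbitrarily large balls
in leaves of $\G$. Let $C_0$ bound all partial sums of the series
$\sigma(y)s(y)$. By compactness, there are $c_0 > 0$ and a compact $G_0 \subset G$
with the following property: for every $x$, each interval in $[-C_0,C_0]$ of length
$\ep/(\lam')^2$ contains an interval $I$ of length $c_0$ with
$\{x\} \times I \subset G_0$. Call $y$ \emph{good} if
\[
    \big( f^{n(y)}y,\ \sigma(y)s(y) \big) \in G_0.
\]

\begin{lemma} \label{lemma:good}
    If $\rho$ is small, then for all values of the $\tau_i$ the following holds.
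    If $y$ is good and $y^*$ is attached to $y$, then $\F_g(y^*)$ has a forward
    iterate meeting $O$.
\end{lemma}
\begin{proof}
    Put $n = n(y)$ and $\xi^i = \xi(f^i y, g^i V_g(y^*))$. The argument for
    \eqref{eq:step}, together with the H\"older dependence of $E^+$ on the map,
    gives
    \[
        \xi^{i+1} = M_{f^i y}\,\xi^i + \delta\psi(f^i y)\,e
            + O\big( |\xi^i|\,(|\xi^i| + \rho)^\alpha \big).
    \]
    As $\ep$ is small and $n\rho^\alpha \to 0$, induction as in
    \cref{lemma:linear} gives $|\xi^i| \le C\delta\,|J^i(y)|$ for $i \le n$.
    Applying $\om$ and summing then gives
    \[
        \frac{\om(\xi^i)}{\delta J^i(y)}
        = s(y) + O\big( \lam^{-i} + \lam^{-\alpha(n-i)} + n\rho^\alpha \big).
    \]
    Suppose that the lemma fails along a sequence $\rho \to 0$. After translating
    by $\Z^d$ and passing to a subsequence, $f^n y \to x$, $g^n y^* \to z$, and
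    $\sigma(y)s(y) \to t$, with $(x,t) \in G_0$. By the choice of $\kappa$,
    $\pi h(z) = \pi h(x)$. Take $i = n-b$ with $b$ fixed in the estimates above.
    For the point $x$ and the leaf $V(z)$, they give in the limit
    \[
        |J_b(x)|\,|\xi_b| \le C
        \quad\text{and}\quad
        J_b(x)\,\om\xi_b = t + O(\lam^{-\alpha b}).
    \]
    By \cref{lemma:slide}, $z \in W^c(x)$, and then $\chi_x(z) = t$.
    Hence $\F(z)$ has a forward iterate meeting $O$. This is an open condition on
    the point and the map, and so it holds for $\F_g(g^n y^*)$ when $\rho$ is small,
    a contradiction.
\end{proof}

It remains to choose the $\tau_i$ so that every leaf has a point attached to a good
point. Some care is needed because the leaves themselves depend on the $\tau_i$.

Take $i_0$ so large that $\sum_{i>i_0}\mu^{-i} < 1/20$ and the terms with $i > i_0$
contribute less than $c_0/4$ to $\sigma(y)s(y)$. Let $\Pi$ be the finite set of
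periodic points of $f$ with period at most $i_0$. Leaves are connected and unbounded
in $\R^d$, so there is $c_1 > 0$ such that every leaf of every $\F_g$ contains a
point at distance more than $2c_1$ from $\Pi$. Choose a small $\ell > 0$ such that,
on $\T^d$,
\begin{equation} \label{eq:noreturn}
    d(f^i x', x) > 10\ell
    \quad\text{if}\quad
    d(x,\Pi) > c_1,\ \ d(x',x) \le 2\ell,\ \ 1 \le |i| \le i_0.
\end{equation}
Let $N = O(\log 1/\rho)$ be such that $(\lam'/\mu)^N \le \rho^{\kappa+1}$.

For $z \in \R^d$, put $x = g^N z$ and let $\Delta(z)$ be the part of the flat graph
$g^N(z + L^+)$ within distance $\ell$ of $x$. For $w \in L^+$, put
\[
    \Delta(z,w) = \{ y \in \Delta(z) : \pi h(y) \in \pi h(x) + w + L' \}.
\]
There is $w_0 > 0$ such that if $|w| \le w_0$, then $\Delta(z,w)$ contains a curve
from a point within $\ell/4$ of $x$ to a point at distance $\ell$ from $x$.

\begin{lemma} \label{lemma:prob}
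    Fix $z$ and $w$ with $|w| \le w_0$. The probability that $d(g^N z,\Pi) > c_1$
    and $\Delta(z,w)$ has no good point is at most $e^{-c/\rho}$.
\end{lemma}
\begin{proof}
    The set $\Delta(z)$ is determined by the restriction of $g$ to the balls
    \[
        B_i = B(g^{N-i}z,\, 2\ell\mu^{-i}), \qquad 1 \le i \le N.
    \]
    For $i = N,\ldots,1$ in turn, reveal the coefficients of all bumps whose
    supports meet $B_i$ in $\T^d$. Each ball is determined by the coefficients
    revealed before it. Conditioned on what has been revealed, $\Delta(z,w)$ is
    known and the other coefficients remain independent and uniform.
    Assume that $x = g^N z$ satisfies $d(x,\Pi) > c_1$.

    By \eqref{eq:noreturn}, the balls $B_i$ with $i \le i_0$ are far from
    $\Delta(z)$. On the $4\rho$-neighbourhoods of the other balls, the function
    $d(x,\cdot)$ takes a set of values of measure at most
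    \[
        \sum_{i_0 < i \le N} (4\ell\mu^{-i} + 8\rho) < \ell/4.
    \]
    The curve in $\Delta(z,w)$ therefore contains at least $c/\rho$ points which are
    more than $4\rho$ from each other and from all of the $B_i$. For each such point
    $y$, pick a bump which equals one at $y$, and call its coefficient $\tau_y$.
    These coefficients are distinct and have not been revealed. The bump of $y$
    vanishes at the other chosen points, and by \eqref{eq:noreturn} it vanishes at
    the first $i_0$ forward iterates of every chosen point.

    Now condition on all coefficients other than the $\tau_y$. Up to an error less
    than $c_0/4$, the number $\sigma(y)s(y)$ is a known constant plus
    $\sigma(y)\tau_y/J(y)$. As $\tau_y$ runs over $[-1,1]$, this expression covers an
    interval in $[-C_0,C_0]$ of length at least $\ep/(\lam')^2$. By the choice of
    $G_0$, there is an interval of values of $\tau_y$, of length bounded below, for
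    which $y$ is good whatever the other coefficients are. The lemma follows by
    independence.
\end{proof}

\begin{proof}[Proof of \cref{prop:visit}]
    Let $z$ run over a $(2\|Df\|)^{-N}\mu^{-N}$-dense finite subset of the unit cube,
    and let $w$ run over a $\rho^\kappa$-dense finite subset of the ball of radius
    $w_0$ in $L^+$. This requires only $\rho^{-O(1)}$ pairs. For small $\rho$,
    \cref{lemma:prob} gives coefficients for which none of the corresponding events
    occurs.

    Take any leaf of $\F_g$ and a point $x^*$ on it with $d(x^*,\Pi) > 2c_1$.
    Lift $x^*$ so that $g^{-N}x^*$ lies in the unit cube, and let $z$ be the closest
    of the chosen points to $g^{-N}x^*$. Then $x = g^N z$ is within $\mu^{-N}$ of
    $x^*$, and so $d(x,\Pi) > c_1$. The set $g^{-N}\Delta(z)$ lies within
    $C\mu^{-N}$ of the leaf $V_g(g^{-N}x^*)$. Iterating, $\Delta(z)$ lies within
    $C(\lam'/\mu)^N \le \rho^\kappa$ of $V_g(x^*)$, measured along $L^\perp$.
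    The vector $\pi h_g(x^*) - \pi h(x)$ is small, so it is within $\rho^\kappa$ of
    one of the chosen $w$.

    There is a good point $y \in \Delta(z,w)$. Write $\pi h(y) = \pi h(x) + w + u$
    with $u \in L'$, and let $y^*$ be the image of $x^*$ under $\Phi_u$ for the map
    $g$. Then $y^* \in \F_g(x^*)$ is attached to $y$, and \cref{lemma:good} applies.
\end{proof}

\begin{proof}[Proof of \cref{thm:dense}]
    Openness was shown in \cref{sec:variations}. Consider an open subset of $\U$ on
    which $\G$ is minimal. For each $n$, the condition that every leaf of $\F$ has a
    forward iterate meeting $B(p,1/n)$ is open by compactness, and it is dense by
    \cref{prop:visit}. By Baire's theorem and \cref{prop:fixed}, a dense set of $f$
    satisfies all of these conditions and has no variation degenerate at $p$.

    Suppose such an $f$ has a variation $\zeta$ which is degenerate at a point $x$.
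    Then $\mathcal{L}^n\zeta$ is degenerate at every point of $f^n\F(x)$. Choose a
    sequence of such points converging to $p$ in $\T^d$, and normalize the variations
    there. A subsequence converges to a variation which is degenerate at $p$.
    This contradiction shows that $f$ is non-degenerate.
\end{proof}

\begin{proof}[Proof of \cref{thm:all,thm:strong}]
    If $L_1 \oplus \cdots \oplus L_j$ does not project densely, then $h$ maps each
    leaf of $W^{i,j}$ into a coset of a proper subtorus. If it does project densely,
    then $W^{1,j}$ is minimal for every $f \in \U$. Suppose that $l<j$ and that
    $W^{l,j}$ is minimal on an open and dense subset of $\U$. By \cref{thm:dense},
    the maps in this subset which are non-degenerate for $(l,j)$ again form an open
    and dense set. For these maps, \cref{thm:criterion} shows that the closure of any
    leaf of $W^{l+1,j}$ contains a leaf of $W^{l,j}$, and is therefore all of $\T^d$.
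    Induction on $l$ proves \cref{thm:all}. The unstable subspace of a hyperbolic
    automorphism always projects densely, and so \cref{thm:strong} follows.
\end{proof}

\begin{thebibliography}{BEFRH}

\bibitem[ACW]{ACW}
A.~Avila, S.~Crovisier, and A.~Wilkinson.
Minimality of strong foliations of Anosov and partially hyperbolic
diffeomorphisms. arXiv:2504.01085.

\bibitem[ALOS]{ALOS}
S.~Alvarez, M.~Leguil, D.~Obata, and B.~Santiago.
Rigidity of $u$-Gibbs measures near conservative Anosov diffeomorphisms on
$\T^3$. arXiv:2208.00126.

\bibitem[BC]{BC}
C.~Bonatti and S.~Crovisier.
Center manifolds for partially hyperbolic sets without strong unstable
connections. \emph{J. Inst. Math. Jussieu} 15 (2016), 785--828.

\bibitem[BDU]{BDU}
C.~Bonatti, L.~J. D\'iaz, and R.~Ures.
Minimality of strong stable and unstable foliations for partially hyperbolic
diffeomorphisms. \emph{J. Inst. Math. Jussieu} 1 (2002), 513--541.

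\bibitem[BEFRH]{BEFRH}
A.~Brown, A.~Eskin, S.~Filip, and F.~Rodriguez Hertz.
Measure rigidity for generalized $u$-Gibbs states and stationary measures via the
factorization method. arXiv:2502.14042.

\bibitem[BQ]{BQ}
Y.~Benoist and J.-F. Quint.
Mesures stationnaires et ferm\'es invariants des espaces homog\`enes.
\emph{Ann. of Math.} 174 (2011), 1111--1162.

\bibitem[CP]{CP}
S.~Crovisier and R.~Potrie.
Robust transitivity versus trapping regions for partially hyperbolic
diffeomorphisms. arXiv:2607.04496.

\bibitem[EPZ]{EPZ}
A.~Eskin, R.~Potrie, and Z.~Zhang.
Geometric properties of partially hyperbolic measures and applications to measure
rigidity. arXiv:2302.12981.

\bibitem[GKS]{GKS}
A.~Gogolev, B.~Kalinin, and V.~Sadovskaya.
Local rigidity for Anosov automorphisms.
\emph{Math. Res. Lett.} 18 (2011), 843--858.

\bibitem[GMK]{GMK}
A.~Gogolev, I.~Maimon, and A.~N. Kolmogorov.
A numerical study of Gibbs $u$-measures for partially hyperbolic diffeomorphisms on
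$\T^3$. \emph{Exp. Math.} 28 (2019), 271--283.

\bibitem[Gog]{Gog}
A.~Gogolev.
Smooth conjugacy of Anosov diffeomorphisms on higher-dimensional tori.
\emph{J. Mod. Dyn.} 2 (2008), 645--700.

\bibitem[Ham]{Ham}
A.~Hammerlindl.
Properties of compact center-stable submanifolds. arXiv:1612.03535.

\bibitem[HPS]{HPS}
M.~Hirsch, C.~Pugh, and M.~Shub.
\emph{Invariant Manifolds}. Lecture Notes in Mathematics 583, Springer, 1977.

\bibitem[Katz]{Katz}
A.~Katz.
Measure rigidity of Anosov flows via the factorization method. arXiv:1910.14091.

\bibitem[KR]{KR}
P.~Koskela and S.~Rohde.
Hausdorff dimension and mean porosity. \emph{Math. Ann.} 309 (1997), 593--609.

\bibitem[NRH]{NRH}
G.~N\'u\~nez and J.~Rodriguez Hertz.
Stable minimality of expanding foliations. arXiv:1908.09079.

\bibitem[PS]{PS}
E.~Pujals and M.~Sambarino.
A sufficient condition for robustly minimal foliations.
\emph{Ergodic Theory Dynam. Systems} 26 (2006), 281--289.

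\bibitem[Rat]{Rat}
M.~Ratner.
Horocycle flows, joinings and rigidity of products.
\emph{Ann. of Math.} 118 (1983), 277--313.

\end{thebibliography}

\end{document}
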